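\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Random times, bounded drifts and Brownian filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to a random time, Brownian motion acquires a drift and the stopping theorem fails. We ask whether the theorem can be restored by passing to another Brownian motion which carries the same information. This amounts to asking whether the solution of $dX=dB+b(t,X)\,dt$ generates a Brownian filtration. We prove that it does if the path dependent drift $b$ is bounded and H\"older continuous of order greater than $1/3$ in the uniform norm, although there may be no strong solution. The exponent is sharp: for a certain bounded drift, H\"older continuous of every order less than $1/3$, the equation has no solution in any Brownian filtration.
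\end{abstract}
\maketitle

\section{Introduction}

Doob's stopping theorem allows one to compute with a martingale at a random instant, and it is lost when that instant may depend on the future. Let $X$ be a Brownian motion and $\rho$ a finite random time. The loss is understood in two ways:

\begin{itemize}
\item The identity
\begin{equation}\label{stop}
\E[M_\rho]=\E[M_0]
\end{equation}
holds for all bounded martingales of $X$ only at the pseudo-stopping times of Williams \cite{W} and Nikeghbali and Yor \cite{NY}. At any other time its solutions form a hyperplane, which Nikeghbali described in \cite{N}.
\item For an observer who is told when $\rho$ occurs, $X$ has a drift $b(t,X)$ up to $\rho$, given by the progressive enlargement formula \cite{J}. The pseudo-stopping times are those for which $b=0$.
\end{itemize}

Both descriptions keep the Brownian motion fixed. They leave open whether the failure belongs to the observer's information or only to the choice of $X$:

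\begin{itemize}
\item Can one find another Brownian motion, carrying the same information up to $\rho$, which has no drift for this observer, so that all its bounded martingales satisfy (\ref{stop})?
\end{itemize}

The drift can be removed by changing the probability (see Kardaras \cite{K}), but here the probability is given. We shall see that the question is then equivalent to a classical one: does the solution of
\begin{equation}\label{sde}
X_t=B_t+\int_0^t b(s,X)\,ds
\end{equation}
generate a \emph{Brownian filtration}, that is, the natural filtration of some Brownian motion? The following is known (see the survey \cite{T98}):

\begin{enumerate}
\item If $b$ is Lipschitz, $B$ itself generates the filtration of $X$. Tsirelson \cite{T75} found a bounded drift for which it does not.
\item Another Brownian motion may succeed where $B$ fails. Feldman and Smorodinsky \cite{FS} gave examples, and \'Emery and Schachermayer \cite{ES} proved that this happens for Tsirelson's drift. \'Emery \cite{E} gave a coupling criterion for filtrations whose only possible defect is at time zero.
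\item Dubins, Feldman, Smorodinsky and Tsirelson \cite{DFST} constructed a law equivalent to Wiener measure whose filtration is not Brownian. Its density can be taken uniformly close to $1$ \cite{FT}; see also \cite{BE}.
\end{enumerate}

The results in (3) bound the density, which gives no bound on the drift. To our knowledge it has remained undecided whether a bounded drift always produces a Brownian filtration. We show that it does not, and we find the critical regularity. H\"older continuity refers to the uniform norm on paths.

\begin{itemize}
\item \emph{If $b$ is bounded and H\"older of some order $\alpha>1/3$, the filtration of $X$ is Brownian, in every dimension} (Theorem \ref{positive}).
\item \emph{There is a bounded drift, H\"older of every order $\alpha<1/3$, for which (\ref{sde}) has no solution in any Brownian filtration, even an infinite dimensional one} (Theorem \ref{negative}).
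\end{itemize}

We do not decide the case $\alpha=1/3$. The exponent can be guessed as follows. If the drifts of two coupled solutions differ by $\theta$ for a unit of time, the paths must separate by about $\theta$. A good coupling confines the separation to a random window of length $\theta^2$. On average, a Lipschitz functional feels such a window only through the area $\theta^3$ between the paths. The new difference of the drifts is therefore $\theta^{3\alpha}$, to be compared with $\theta$.

\noindent In Section 2, we fix the notation and collect three simple tools.

\noindent In Section 3, we construct a generating Brownian motion when $\alpha>1/3$.

\noindent In Section 4, we construct the counterexample. This also gives a short proof of the results quoted in (3).

\noindent In Section 5, we answer the question on random times. In particular, the stopping theorem cannot be restored at a certain exponential time which is almost independent of $X$.

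\section{Some facts about drifts and filtrations}

Filtrations are augmented in the usual way. Let $\mathcal C$ be the space of continuous paths $x:\mathbb R_+\to\mathbb R^d$ with $x_0=0$, and let $\WW$ denote Wiener measure and its expectation. We use the maximum norm on $\mathbb R^d$ and put $\|x\|_t=\sup_{s\le t}|x_s|$.

\begin{defn}
A \emph{drift} is a bounded Borel map $b:\mathbb R_+\times\mathcal C\to\mathbb R^d$ such that $b(t,x)$ depends only on the restriction of $x$ to $[0,t]$. It is \emph{$\alpha$-H\"older} if, for some $\beta$ and all $t,x,y$,
\begin{equation}\label{holder}
|b(t,x)|\le\beta,\qquad |b(t,x)-b(t,y)|\le\beta\|x-y\|_t^\alpha .
\end{equation}
A \emph{solution of (\ref{sde}) in a filtration} is an adapted process $X$ for which $B$ is a Brownian motion of that filtration.
\end{defn}

By Girsanov's theorem \cite{RY}, solutions exist and all have the same law $\QQ$. Its density with respect to $\WW$ up to time $t$ is
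\begin{equation}\label{density}
N_t=\exp\Big(\int_0^t b(s,X)\cdot dX_s-\frac12\int_0^t\sum_i b^i(s,X)^2\,ds\Big).
\end{equation}

\begin{lem}\label{compare}
Let $U$ be a Brownian motion of some filtration plus the integral of a progressive process bounded by $\beta$. If $\Phi$ is a Borel functional of the path on $[0,T]$ with $0\le\Phi\le2$, then for all $R,p\ge1$,
$$\E[\Phi(U)]\le R\,\WW[\Phi]+CR^{-p},$$
where $C$ depends only on $p,\beta,d,T$.
\end{lem}

\begin{proof}
On $[0,T]$, $U$ is a Brownian motion under an equivalent probability $\PP'$, and $f=d\PP/d\PP'$ has moments of all orders bounded in terms of $\beta,d,T$. Split $\E'[f\Phi(U)]$ according to whether $f\le R$.
\end{proof}

\begin{lem}\label{lusin}
Let $U_k\to U$ in probability in a Polish space, the laws being uniformly absolutely continuous with respect to one probability. Then $f(U_k)\to f(U)$ in probability for every Borel map $f$ into a Polish space.
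\end{lem}

\begin{proof}
By Lusin's theorem, $f$ is continuous on a compact set to which all these laws give mass as close to $1$ as we wish.
\end{proof}

\begin{lem}\label{generate}
Let $W$ be a Brownian motion of the filtration $(\F_t)$ of $X$. If $X$ is almost surely a function of $W$, then $W$ generates $(\F_t)$.
\end{lem}

\begin{proof}
The increments of $W$ after $t$ are independent of $\F_t$. Hence $\varphi(X_t)=\E[\varphi(X_t)\mid\F_t]$ is a function of $(W_s)_{s\le t}$ for every bounded Borel $\varphi$.
\end{proof}

\section{A generating Brownian motion when $\alpha>1/3$}

Let $X$ solve (\ref{sde}) in its own filtration $(\F_t)$. Let $\mathcal H$ be the set of predictable processes whose values are diagonal matrices with diagonal entries $\pm1$. It is complete for the distance of $L^2(e^{-t}dt\otimes\PP)$. For $H\in\mathcal H$, the process $W^H=\int H\,dB$ is a Brownian motion of $(\F_t)$.

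\begin{thm}\label{positive}
Let $b$ be an $\alpha$-H\"older drift with $\alpha>1/3$. Then $(\F_t)$ is generated by a $d$-dimensional Brownian motion. More precisely, the $H$ for which $W^H$ generates $(\F_t)$ form a dense $G_\delta$ subset of $\mathcal H$.
\end{thm}

The proof couples $X$ with the solution of a Lipschitz equation. Since $b$ is bounded, we may lower $\alpha$ and assume $1/3<\alpha<2/3$. For $0<\delta\le1$, put
$$b^i_\delta(t,x)=\inf_y\big\{b^i(t,y)+\beta\delta^{\alpha-1}\|x-y\|_t\big\},$$
where $y$ runs over a countable dense subset of $\mathcal C$. By (\ref{holder}), $b_\delta$ is a drift and
\begin{equation}\label{approx}
\begin{gathered}
|b_\delta|\le\beta,\qquad |b_\delta-b|\le\beta\delta^\alpha,\\
|b_\delta(t,x)-b_\delta(t,y)|\le\beta\delta^{\alpha-1}\|x-y\|_t .
\end{gathered}
\end{equation}

\subsection{The influence of a short interval}

Let $F:\mathcal C\to[-1,1]$ be $1$-Lipschitz for $\|\cdot\|_1$, and let $I\subset[0,2]$ be a compact interval. Write $x^I$ for the path $x$ made affine on $I$, and let $\xi$ be a Brownian bridge on $I$, extended by zero. Put
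$$G_I(x)=\big|F(x)-\E[F(x^I+\xi)]\big|.$$
Then $0\le G_I\le2$, the function $G_I$ is $2$-Lipschitz for $\|\cdot\|_2$, and
\begin{equation}\label{twopaths}
|F(x)-F(y)|\le G_I(x)+G_I(y)\quad\text{if $x=y$ off the interior of $I$.}
\end{equation}

\begin{lem}\label{influence}
If $I_1,\dots,I_k$ have disjoint interiors and lengths at most $h$, then $\sum_j\WW[G_{I_j}]\le\sqrt h$.
\end{lem}

\begin{proof}
By polygonal interpolation, mollification and dominated convergence, we may assume that $F$ is a smooth function of finitely many values $x^i_s$. The Lipschitz condition then reads $\sum_{s,i}|\partial_{s,i}F|\le1$.

We use the rotation argument of Maurey and Pisier \cite{P}. Let $x$ have law $\WW$, and let $\xi,\xi'$ be bridges on $I$, all three independent. The bridge $\xi_\varphi=\xi\cos\varphi+\xi'\sin\varphi$ and its derivative in $\varphi$ are again independent bridges, and $x^I+\xi_\varphi$ has law $\WW$. Integrating over $0\le\varphi\le\pi/2$ and using $\E|\xi^i_s|\le\sqrt h/2$, we get
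$$\WW[G_I]\le\E\big|F(x^I+\xi)-F(x^I+\xi')\big|
\le\frac{\pi\sqrt h}{4}\sum_{s\in\operatorname{int}I}\sum_i\WW\big[|\partial_{s,i}F|\big].$$
It remains to sum over the intervals.
\end{proof}

\subsection{A coupling with a Lipschitz equation}

We alternate synchronous and mirror couplings \cite{LR}. The result is a discrete version of the sticky coupling used by Eberle and Zimmer \cite{EZ} for diffusions with different drifts. What has to be added here is a control of the effect of past separations on a path dependent drift.

Let $\eps$ be a small power of $1/2$, let $\Delta=\eps^{16}$, and call the multiples of $\Delta$ \emph{grid points}. Constants $C$ do not depend on $\eps$. We define $K\in\mathcal H$ and
$$Y_t=\int_0^tK_s\,dB_s+\int_0^tb_\eps(s,Y)\,ds,\qquad D=X-Y,$$
by the following rule. Each coordinate $i$ goes through its own sequence of \emph{rounds}; we omit $i$ from the notation for their times. Put $T_0=0$. Round $j$ starts at $T_{j-1}$, when $D^i=0$, and
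$$S_j=\text{the first grid point}>T_{j-1},\qquad T_j=\inf\{t\ge S_j:D^i_t=0\}.$$
The $i$-th entry of $K$ is $1$ on $(T_{j-1},S_j]$ and $-1$ on $(S_j,T_j]$. There are finitely many switches in bounded time, and between them $Y$ is given by Picard iteration. Thus $Y$ is well defined and adapted to $(\F_t)$.

We call $T_j-S_j$ the \emph{duration} of the round, and we put
$$\lambda_j=\frac{|D^i_{S_j}|}{\Delta}\le2\beta,\qquad h_j=\frac{\eps}{\lambda_j\vee\eps^{1/3}}\le\eps^{2/3}.$$
The round is \emph{good} if its duration is at most $h_j$. Let $\zeta$ be the smallest of the times $S_j+h_j$ over the rounds, of all coordinates, which are not good. It is a stopping time.

For $0\le r\le T_j-S_j$ we have $|D^i_{S_j+r}|\le\Delta\lambda_j+2(\widehat B_r+\beta r)$, where $\widehat B$ is a Brownian motion independent of $\F_{S_j}$. The law of the minimum of Brownian motion with drift therefore gives
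\begin{equation}\label{survive}
\PP[T_j-S_j>h\mid\F_{S_j}]\le C\Delta\lambda_j/\sqrt h,\qquad 0<h\le1 .
\end{equation}

The next proposition is the main estimate. Before $\zeta$ the two paths are allowed to separate by about $\eps^{1/3}$, but a given Lipschitz functional changes only by about $\eps$.

\begin{prop}\label{key}
For every $\kappa\in(0,1)$ there is a constant $C$ such that, whenever $t\le1$ and $F:\mathcal C\to[-1,1]$ is $1$-Lipschitz for $\|\cdot\|_t$,
$$\E\big[|F(X)-F(Y)|;\,t<\zeta\big]\le C\eps^{1-\kappa}.$$
\end{prop}

\begin{proof}
We replace the coordinates one at a time, so we fix $i$. Let $U^j$ be the process whose coordinates of index less than $i$ are those of $Y$, whose coordinates of index greater than $i$ are those of $X$, and whose $i$-th coordinate is $Y^i$ on $[0,T_j]$ and $X^i$ afterwards. Define $U^\infty$ in the same way, with $i$-th coordinate $Y^i$ throughout.

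Let $j$ be the round with $T_{j-1}\le t<T_j$, and let $M$ be the maximum of $|D^i|$ on $[T_{j-1},t]$. On $\{t<\zeta\}$ all earlier rounds are good, so that
\begin{equation}\label{telescope}
|F(U^0)-F(U^\infty)|\le M+\sum_{l\ \mathrm{good},\ S_l\le1}|F(U^l)-F(U^{l-1})| .
\end{equation}
Below, $h$ always denotes a power of $1/2$ in $[\eps^{12},\eps^{2/3}]$. There are $O(\log(1/\eps))$ such values. As $\kappa$ is arbitrary, we may lose this factor and fixed powers of $\eps^{-\kappa}$.

\smallskip
\emph{Step 1: the round in progress.} On $\{t-S_j\le2h\}$, the variable $M$ is at most $2\beta\Delta+4\beta h$ plus twice the oscillation of $B^i$ on $[(t-2h)^+,t]$. This bound has $L^p$ norm at most $C_p\sqrt h$. In particular, the event $\{t-S_j\le\eps^2\}$ contributes at most $C\eps$ to $\E[M]$.

Suppose that $t<\zeta$ and $h<t-S_j\le2h$. Then $h<h_j$, so $\lambda_j\le\eps/h$. Moreover $S_j$ is one of at most $h/\Delta$ given grid points, and the duration exceeds $h$. By (\ref{survive}), this event has probability at most $C\eps/\sqrt h$. By H\"older's inequality it contributes at most $C\sqrt h\,(\eps/\sqrt h)^{1-\kappa}\le C\eps^{1-\kappa}$.

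\smallskip
\emph{Step 2: reduction of the sum to Wiener measure.} For each $h$, consider the cells $c=[mh,(m+1)h)$, $0\le m\le1/h$, and the intervals $I(c)=[(m-1)^+h,(m+3)h]$. These intervals fall into four families with disjoint interiors. Lemma \ref{influence} gives
\begin{equation}\label{sumG}
\sum_c\WW[G_{I(c)}]\le8\sqrt h .
\end{equation}
If $S_l\in c$ and the duration of round $l$ is at most $2h$, then $U^{l-1}$ and $U^l$ agree off the interior of $I(c)$, so (\ref{twopaths}) applies to them.

The start of a long round is not a stopping time, and the path which follows it is not typical. To describe this path, put $\eta=\Delta\min(\eps/h,2\beta)$, and let $v$ be the right end of $c$. For $u\in c$, let $\Gamma_u$ be the set of paths $x$ such that, for one of the two signs,
$$\pm(x^i_s-x^i_u)+\beta(s-u)\ge-\eta\qquad\text{for all }s\in[u,v].$$
Suppose that round $l$ is good, that $S_l=u\in c$ and that its duration exceeds $h$. Then $|D^i_u|\le\eta$, and $D^i$ keeps its sign on $[u,v]$. On this interval,
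$$D^i_s-D^i_u=2(X^i_s-X^i_u)-q_s=-2(Y^i_s-Y^i_u)+q_s,$$
where $q_s=\int_u^s(b^i(r,X)+b^i_\eps(r,Y))\,dr$ satisfies $|q_s|\le2\beta(s-u)$. Hence both $U^{l-1}$ and $U^l$ belong to $\Gamma_u$.

For a grid point $u$, let $(U_u^-,U_u^+)$ be $(U^{l-1},U^l)$ if $u=S_l$ for some $l$, and $(U^\infty,U^\infty)$ otherwise. Since $S_l$ is known at time $T_{l-1}$, each of $U_u^\pm$ switches from $Y^i$ to $X^i$ at a stopping time, possibly infinite, at which the two agree. Each is therefore a Brownian motion plus a drift bounded by $\beta$.

We apply Lemma \ref{compare} to $U_u^\pm$ with $R=\eps^{-\kappa}$ and $p=17/\kappa$. There are at most $\eps^{-16}$ grid points in $(0,1]$. The expected contribution to (\ref{telescope}) of the good rounds with duration in $(h,2h]$ is thus at most
\begin{equation}\label{reduced}
2\eps^{-\kappa}\sum_c\ \sum_{\text{grid points }u\in c}\WW[\one_{\Gamma_u}G_{I(c)}]+C\eps .
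\end{equation}
For the rounds of duration at most $\eps^{12}$, the same bound holds with $h=\eps^{12}$ and without the indicator. By (\ref{sumG}), the double sum is then at most $8h^{3/2}/\Delta=8\eps^2$. It remains to estimate (\ref{reduced}).

\smallskip
\emph{Step 3: an occupation time.} Let $m_c(x)$ be the Lebesgue measure of $\{u\in c:x\in\Gamma_u\}$. We claim that
\begin{equation}\label{occupation}
\|m_c\|_{L^p(\WW)}\le C_p\,\eta\sqrt h\qquad\text{for every }p\ge1 .
\end{equation}
Indeed, with $V_s=\pm x^i_s+\beta s$, the condition defining $\Gamma_u$ reads $V_u-\min_{[u,v]}V\le\eta$. By Girsanov's theorem and the Cauchy--Schwarz inequality, we may suppose that $V$ is a Brownian motion. Read backwards from $v$, the process $V_u-\min_{[u,v]}V$ is then a reflected Brownian motion. Its occupation time of $[0,\eta]$ has the law of $\int_{-\eta}^\eta\ell^a_h\,da$, where $\ell^a$ is Brownian local time at $a$. Since $\|\ell^a_h\|_{L^p}\le C_p\sqrt h$, the claim follows.

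The shifts $\vartheta_rx=x_{r+\cdot}-x_r$ preserve $\WW$. If $u\in c$ is a grid point and $0\le r<\Delta$, then $u+r\in c$, and $\vartheta_rx\in\Gamma_u$ implies $x\in\Gamma_{u+r}$. The variable $o(x)=\sup_{r\le\Delta}\|\vartheta_rx-x\|_2$ has $L^2$ norm at most $C\sqrt{\Delta\log(1/\Delta)}\le C\eps^7$. Averaging over $r$, we obtain
\begin{align*}
\sum_{\text{grid points }u\in c}\WW[\one_{\Gamma_u}G_{I(c)}]
&\le\frac1\Delta\WW\big[m_c\,(G_{I(c)}+2o)\big]\\
&\le\frac{\eta\sqrt h}{\Delta}\big(\eps^{-\kappa}\WW[G_{I(c)}]+C\eps^7\big).
\end{align*}
In the last line we cut $m_c$ at the level $\eps^{-\kappa}\eta\sqrt h$ and used (\ref{occupation}). There are at most $2/h$ cells. By (\ref{sumG}), the double sum in (\ref{reduced}) is at most
$$\min(\eps/h,2\beta)\,\big(8\eps^{-\kappa}h+C\eps^7h^{-1/2}\big)\le C\eps^{1-\kappa},$$
because $h\ge\eps^{12}$. This completes the proof.
\end{proof}

\begin{prop}\label{close}
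As $\eps\to0$, both $\|X-Y\|_1$ and the Lebesgue measure of $\{t\le1:K_t\ne\mathrm{Id}\}$ tend to zero in probability.
\end{prop}

\begin{proof}
Fix $\kappa$ such that $\alpha'=\alpha(1-\kappa)>1/3$. For $t\le1$, put
$$\gamma_t=|b(t,X)-b_\eps(t,Y)|\,\one_{\{t<\zeta\}}\le2\beta.$$
Let $\eps\le\delta\le1$ and $F_i=\beta^{-1}\delta^{1-\alpha}b^i_\delta(t,\cdot)$. By (\ref{approx}), Proposition \ref{key} applies to $F_i$, and
$$\gamma_t\le3\beta\delta^\alpha+\beta\delta^{\alpha-1}\max_i|F_i(X)-F_i(Y)|.$$
Hence $\PP[\gamma_t>4\beta\delta^\alpha]\le C\eps^{1-\kappa}/\delta$. Since $3\alpha/2<1$, integration of this tail gives
\begin{equation}\label{moment}
\E[\gamma_t^{3/2}]\le C\eps^{3\alpha'/2},\qquad\E[\gamma_t]\le C\eps^{\alpha'} .
\end{equation}

On $\{S_j<\zeta\wedge1\}$ we have $\Delta\lambda_j\le\int_{T_{j-1}}^{S_j}\gamma_t\,dt$. This interval has length at most $\Delta$, so Jensen's inequality also gives $\Delta\lambda_j^{3/2}\le\int_{T_{j-1}}^{S_j}\gamma_t^{3/2}dt$. We apply (\ref{survive}) with $h=h_j$ and sum over the rounds of all coordinates:
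\begin{align*}
\PP[\zeta\le1]&\le C\,\E\Big[\sum_{S_j<\zeta\wedge1}\Delta\lambda_j\,(\lambda_j\vee\eps^{1/3})^{1/2}\eps^{-1/2}\Big]\\
&\le C\int_0^1\big(\eps^{-1/2}\E[\gamma_t^{3/2}]+\eps^{-1/3}\E[\gamma_t]\big)\,dt .
\end{align*}
By (\ref{moment}), this tends to zero because $\alpha'>1/3$.

On $\{\zeta>1\}$, the mirror coupling is used on $[0,1]$ for at most $\eps^{2/3}$ in each round. The continuity of $B$ thus gives $\|D\|_1\to0$ in probability. By (\ref{holder}) and (\ref{approx}), the finite variation part of $D$ tends to zero as well. So does its martingale part $\int(\mathrm{Id}-K)\,dB$, and hence the bracket of that martingale. This is the second assertion.
\end{proof}

By Brownian scaling, such couplings exist on every interval $[0,T]$.

\subsection{From the coupling to a generator}

Criteria which turn couplings into generators go back to Vershik; see \cite{E}. Because $K$ is almost always the identity, a direct category argument is available here.

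\begin{proof}[Proof of Theorem \ref{positive}]
Let $\mathcal O_n$ be the set of $H\in\mathcal H$ for which some Borel map $f:\mathcal C\to\mathcal C$ satisfies
$$\E\big[1\wedge\|X-f(W^H)\|_n\big]<1/n.$$
By Lemma \ref{generate}, $W^H$ generates $(\F_t)$ exactly when $H\in\bigcap_n\mathcal O_n$. If $H_k\to H$, then $W^{H_k}\to W^H$ in probability, and all have law $\WW$. By Lemma \ref{lusin}, $\mathcal O_n$ is open. By Baire's theorem, it suffices to prove that it is dense.

Consider the processes $H_t=g(t,X)$ for which there are times $0=s_0<\dots<s_k=T$, with $T\ge n$, such that $g(t,x)=g_j(x)$ on $(s_j,s_{j+1}]$ and $g=\mathrm{Id}$ after $T$. Here $g_j$ is a Borel function of the path up to $s_j$. These processes are dense in $\mathcal H$. Fix one of them, take the coupling $(Y,K)$ on $[0,T]$, and put
$$H^\eps_t=g(t,Y)K_t\quad(t\le T),\qquad H^\eps_t=\mathrm{Id}\quad(t>T).$$
Proposition \ref{close} and Lemmas \ref{compare} and \ref{lusin} show that $g_j(Y)\to g_j(X)$ in probability, and then that $H^\eps\to H$. On $[0,T]$,
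$$Y_t=\int_0^tg(s,Y)\,dW^{H^\eps}_s+\int_0^tb_\eps(s,Y)\,ds .$$
As $b_\eps$ is Lipschitz, this equation can be solved path by path on the successive intervals $[s_j,s_{j+1}]$. Hence $Y$ is, on $[0,T]$, a Borel function of $W^{H^\eps}$. Since $\|X-Y\|_T\to0$ in probability, $H^\eps\in\mathcal O_n$ for small $\eps$.
\end{proof}

\begin{ex}\label{nostrong}
The change of Brownian motion cannot be avoided for any $\alpha<1$, as a smoothing of Tsirelson's drift \cite{T75} shows. Take $d=1$, $J_n=[2^{-n-1},2^{-n}]$ and $a_n=2^{-n^2}$ for $n\ge1$. Let $\xi_n$ and $\eta_n$ be the increments of $X$ and $B$ over $J_n$, divided by $a_n|J_n|$. Let $g_n$ be continuous and $1$-periodic, equal to $r$ for $0\le r\le1-2^{-n}$, and affine on $[1-2^{-n},1]$. Put $b=a_ng_n(\xi_{n+1})$ inside $J_n$, and $b=0$ elsewhere. On $J_n$ this drift has size at most $a_n$ and Lipschitz constant $2^{O(n)}$. It is therefore $\alpha$-H\"older for all $\alpha<1$.

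We have $\xi_n=\eta_n+g_n(\xi_{n+1})$, where $\eta_n$ is Gaussian, independent of $\xi_{n+1}$, with variance tending to infinity. Outside an event of probability $C2^{-n}$, it follows that $\xi_n\equiv\eta_n+\dots+\eta_{m-1}+\xi_m$ modulo $1$ for all $m>n$. Also $\E[e^{2\pi i\xi_m}]\to0$. Conditioning on the increments of $B$ after $2^{-m}$ and letting $m\to\infty$, we find $\E\big|\E[e^{2\pi i\xi_n}\mid B]\big|\le C2^{-n}$. So $X$ is not a function of $B$.
\end{ex}

\section{A bounded drift with a non Brownian filtration}

In this section $d=1$. Adding driftless coordinates gives examples in every dimension.

\begin{thm}\label{negative}
For every $\eps\in(0,1)$ there is a drift $b$ such that:
\begin{enumerate}
\item $|b|\le\eps$, and $b$ is $\alpha$-H\"older for every $\alpha<1/3$;
\item the density (\ref{density}) satisfies $|N_t-1|\le\eps\,(t^2\wedge1)$ for all $t$;
\item equation (\ref{sde}) has no solution in the filtration of a Brownian motion, or of a L\'evy process, with finitely or countably many coordinates.
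\end{enumerate}
In particular, the filtration of the solution is not Brownian.
\end{thm}

The obstruction is of the kind used by Tsirelson in \cite{T97}; see also \cite{BEKSY,BE}. In a Brownian filtration, resampling the noise near time zero has little effect. Our drift will instead pass any disagreement from one dyadic interval to the next. It does so by transmitting a polynomial fingerprint of the recent path, a standard device for testing the equality of long words \cite[Chapter 7]{MR}.

\subsection{The construction}

For $n\ge n_0$, where $n_0$ will be large, put
\begin{gather*}
J_n=[2^{-n-1},2^{-n}],\qquad a_n=2^{-n^2},\qquad k_n=3n^2,\qquad\tau_n=\frac{|J_n|}{3k_n},\\
\theta_n=\frac{2^na_n}{\tau_n}=2^{-n^2+O(n)},\qquad\delta_n=2^{-n}a_{n+1}^3=2^{-3n^2+O(n)} .
\end{gather*}
Divide $J_n$ into $a_n^{-2}$ equal \emph{pieces}, with right ends $t_{n,j}$. The \emph{word} of a path $x$ on $J_n$ is
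$$w_n(x)=\big(\lfloor x(t_{n,j})/a_n\rfloor\big)_{1\le j\le a_n^{-2}} .$$
Divide $J_n$ also into $3k_n$ \emph{slots} of length $\tau_n$. Identify, as sets, $\{0,1\}^{k_n}$, the integers modulo $2^{k_n}$ and the field with $2^{k_n}$ elements. We define:

\begin{itemize}
\item the polynomial $P_n(x)$ over this field, of degree less than $a_{n+1}^{-2}$, whose coefficients are the letters of $w_{n+1}(x)$ modulo $2^{k_n}$;
\item the element $s_n(x)$ of the field given by the signs of the increments of $x$ over the first $k_n$ slots;
\item the \emph{message} $c_n(x)\in\{0,1\}^{2k_n}$, which consists of $s_n(x)$ followed by the value of $P_n(x)$ at $s_n(x)$.
\end{itemize}

The message is discontinuous in $x$, so we switch it off near its discontinuities. Let $m_n(x)$ be the smallest among the distances from the values $x(t_{n+1,j})$ to $a_{n+1}\mathbb Z$ and the absolute values of the increments over the first $k_n$ slots. Put $\psi_n=1\wedge(m_n/\delta_n)$. Fix a smooth $\chi:\mathbb R\to[0,1]$ with compact support, equal to $1$ on $[-1,1]$. On slot number $k_n+j$ of $J_n$, for $1\le j\le2k_n$, we set
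$$b(t,x)=\theta_n\,\psi_n(x)\,c_{n,j}(x)\,\chi(x_t).$$
At all other times $b=0$.

\begin{proof}[Proof of (1) and (2)]
Let $t$ lie in one of these slots and let $r=\|x-y\|_t$. We have $|m_n(x)-m_n(y)|\le2r$. If $c_n(x)\ne c_n(y)$, then a letter or a sign differs, so both $m_n(x)$ and $m_n(y)$ are at most $2r$. In either case,
$$|b(t,x)-b(t,y)|\le C\theta_n\min(1,r/\delta_n)\le C\theta_n\delta_n^{-\alpha}r^\alpha .$$
The sequence $\theta_n\delta_n^{-\alpha}=2^{-(1-3\alpha)n^2+O(n)}$ is bounded when $\alpha<1/3$. This proves (1) for large $n_0$.

By It\^o's formula, the integral of $\chi(X)\,dX$ over a subinterval of $[0,1]$ is bounded by a constant under $\WW$. Hence, for $t\in J_n$,
$$|\log N_t|\le C\sum_{m\ge n}k_m\theta_m=2^{-n^2+O(n)} .$$
Since $N$ is constant after $2^{-n_0}$, (2) holds for large $n_0$.
\end{proof}

\subsection{The persistence of a disagreement}

\begin{lem}\label{persist}
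There is a constant $C$ such that, for any two solutions $X,X'$ in a common filtration $(\G_t)$ and any $n\ge n_0$,
$$\PP\big[w_{n+1}(X)\ne w_{n+1}(X'),\ w_n(X)=w_n(X')\big]\le C2^{-n}.$$
\end{lem}

\begin{proof}
Call a path $x$ \emph{regular} if $\psi_n(x)=1$, if $\|x\|_{2^{-n}}<1$, and if $x$ oscillates by at most $a_n/2$ on each piece of $J_n$. Under $\WW$, the first condition fails with probability at most
$$Ca_{n+1}^{-3}\delta_n+Ck_n\delta_n\tau_n^{-1/2}\le C2^{-n}.$$
The other two fail with probability at most $Ca_n^{-2}\exp(-c2^n)$. As $N\le2$, both $X$ and $X'$ are regular outside an event of probability $C2^{-n}$.

If two regular paths have different words $w_{n+1}$, they have different polynomials $P_n$, because $2^{k_n}>2/a_{n+1}$. These polynomials are known at the beginning of $J_n$. The drift vanishes on the first $k_n$ slots, so $s_n(X)$ is uniform and independent of $\G_{2^{-n-1}}$. The two messages can agree only if $s_n(X)$ is a root of $P_n(X)-P_n(X')$. Hence the probability that the polynomials differ while the messages agree is at most $a_{n+1}^{-2}2^{-k_n}\le C2^{-n}$.

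Let $\Gamma$ be the event that the messages differ and $\psi_n(X)=\psi_n(X')=1$. On $\Gamma$, let $[v,v+\tau_n]$ be the first slot which carries different bits. Both $\Gamma$ and $v$ are known at the end of slot $k_n$. Put $D=X-X'$ and
$$\sigma=(v+\tau_n)\wedge\inf\{t\ge v:|D_t|\ge2a_n\text{ or }|X_t|\vee|X'_t|\ge1\}.$$
Between $v$ and $\sigma$, the process $D$ is a martingale plus the constant drift $\pm\theta_n$, whose sign is known at $v$. Moreover $|D_\sigma-D_v|\le4a_n$. The stopping theorem gives $\theta_n\E[\sigma-v;\Gamma]\le4a_n$, so that
$$\PP[\Gamma,\ \sigma=v+\tau_n]\le\frac{4a_n}{\theta_n\tau_n}=4\cdot2^{-n}.$$
Finally, if $\sigma<v+\tau_n$ and both paths are regular, then $|D_\sigma|\ge2a_n$. It follows that $|D|\ge a_n$ at the right end of the piece containing $\sigma$, and so $w_n(X)\ne w_n(X')$.
\end{proof}

\begin{proof}[Proof of (3)]
Suppose that $X$ is a solution in the filtration of a L\'evy process $W$. Take an independent copy $W''$, let $u=2^{-m}$, and put
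$$W'_t=W''_{t\wedge u}+W_t-W_{t\wedge u}.$$
Let $X'$ be obtained from $W'$ as $X$ is from $W$. In the filtration $(\G_t)$ of $(W,W'')$, both $W$ and $W'$ have increments independent of the past. The martingales of their own filtrations are therefore $(\G_t)$ martingales, and $X$ and $X'$ are solutions in $(\G_t)$.

The two solutions are independent up to time $u$, so
$$\PP[w_m(X)=w_m(X')]\le\PP[|X_u-X'_u|\le a_m]\le C2^{-m}.$$
By Lemma \ref{persist}, $\PP[w_n(X)=w_n(X')]\le C2^{-n}$ for all $m>n$, with $C$ independent of $m$ and $n$. Fix $n$ so that this bound is less than $1/2$.

On the other hand, the $\sigma$-fields generated by the increments of $W$ after $2^{-m}$ increase to $\sigma(W)$. With probability tending to $1$ as $m\to\infty$, the discrete variable $w_n(X)$ thus coincides with a function of these increments. They are shared by $W'$, so $\PP[w_n(X)=w_n(X')]\to1$. This is a contradiction.
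\end{proof}

\section{Restoring the stopping theorem at a random time}

Now $X$ is a real Brownian motion under $\PP$, with filtration $(\F_t)$. Let $\rho$ be a finite random time which avoids the $(\F_t)$ stopping times. We assume that Az\'ema's supermartingale $Z_t=\PP[\rho>t\mid\F_t]$, which is then continuous, is strictly positive.

We use the following standard facts \cite{J,K}. One has $Z=Ne^{-\Lambda}$, where $N$ is a positive local martingale with $N_0=1$ and $\Lambda$ is continuous and increasing. The dual projection of $\one_{\{\rho\le t\}}$ is $A=\int Z\,d\Lambda$. If $N$ is written in the form (\ref{density}), then $X_{t\wedge\rho}-\int_0^{t\wedge\rho}b(s,X)\,ds$ is a martingale of the progressively enlarged filtration. We call $b$ the \emph{drift of $\rho$}, and we assume that it is bounded.

\begin{defn}
Let $(\G_t)$ be the filtration generated by $X_{t\wedge\rho}$ and $\one_{\{\rho\le t\}}$. We say that $\rho$ is \emph{reducible} if there is a continuous $(\G_t)$ martingale $W$, with $W_0=0$ and $\langle W\rangle_t=t\wedge\rho$, which together with $\one_{\{\rho\le t\}}$ generates $(\G_t)$.
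\end{defn}

\begin{rem}
Continue $W$ after $\rho$ by an independent Brownian motion. One obtains a Brownian motion of a filtration in which $\rho$ is a stopping time. All its bounded martingales satisfy (\ref{stop}), so $\rho$ is a pseudo-stopping time for it, and no information about $X$ before $\rho$ has been lost.
\end{rem}

\begin{prop}\label{equiv}
The time $\rho$ is reducible if and only if the filtration of the solution of (\ref{sde}), with the drift of $\rho$, is generated by a real Brownian motion.
\end{prop}

\begin{proof}
As $\QQ$ is locally equivalent to $\WW$, an adapted functional of $X$ can be considered under either law. We first show that, for a continuous $(\F_t)$ adapted process $V$ with $V_0=0$, the process $V_{t\wedge\rho}$ is a $(\G_t)$ local martingale if and only if $V$ is a local martingale under $\QQ$.

By stopping, we may assume that $V$ is bounded. The fields $\G_s$ and $\F_s$ have the same trace on $\{\rho>s\}$, and for $\Gamma\in\F_s$ and $t>s$,
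$$\E\big[V_{t\wedge\rho}-V_s;\,\Gamma,\rho>s\big]=\E\Big[V_tZ_t-V_sZ_s+\int_s^tV\,dA;\,\Gamma\Big].$$
So the first property says that $VZ+\int VZ\,d\Lambda$ is a martingale. Either property makes $VN$ a semimartingale, and this process then equals $\int e^{-\Lambda}d(VN)$. Both are thus equivalent to $VN$ being a local martingale.

If $V$ is a generating Brownian motion under $\QQ$, then $W_t=V_{t\wedge\rho}$ has the required properties. Indeed, on $\{s<\rho\}$ the variable $X_s$ is a fixed function of $(W_r)_{r\le s}$.

Conversely, let $W$ be as in the definition. On $\{\rho>t\}$, its path up to $t$ coincides with an $\F_t$ measurable continuous path. Since $Z_t>0$, an event of $\F_t$ which holds on $\{\rho>t\}$ holds almost surely. These paths are therefore consistent, and define a continuous adapted process $V$ with $V_{t\wedge\rho}=W_t$. Under $\QQ$ it is a local martingale, with bracket $t$ for the same reason, hence a Brownian motion. On $\{\rho>t+1\}$, the variable $X_t$ is a function of $(V_s)_{s\le t+1}$, and again this holds almost surely. Lemma \ref{generate} concludes the proof.
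\end{proof}

\begin{thm}\label{times}
\leavevmode
\begin{enumerate}
\item If the drift of $\rho$ is $\alpha$-H\"older for some $\alpha>1/3$, then $\rho$ is reducible.
\item For every $\eps\in(0,1/4)$ there is, on an extension of Wiener space, a standard exponential time $\rho$ which is not reducible and has the following properties. Its drift is bounded by $\eps$ and is $\alpha$-H\"older for every $\alpha<1/3$. The law of $(X,\rho)$ has a density between $1-4\eps$ and $1+4\eps$ with respect to the product of its marginals.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Theorem \ref{positive} and Proposition \ref{equiv}. For (2), take $b$ and $N$ from Theorem \ref{negative}, and put
$$R_t=\int_t^\infty\frac{N_s-1}{s^2}\,ds,\qquad\Sigma_t=e^{-t}(1+tR_t)=te^{-t}\int_t^\infty\frac{N_s}{s^2}\,ds .$$
We have $|R_t|\le2\eps$, $|tR_t|\le\eps$ and $|N_t-1|\le\eps t$. Hence $\Sigma_{0+}=1$, $\Sigma_\infty=0$, and
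$$-e^t\,\Sigma'_t=1+tR_t-R_t+\frac{N_t-1}{t}\in[1-4\eps,1+4\eps].$$
We may therefore choose $\rho$ with $\PP[\rho>t\mid\F_\infty]=\Sigma_t$. It has a conditional density, so it avoids stopping times. Since $N$ is a bounded martingale,
$$Z_t=\E[\Sigma_t\mid\F_t]=e^{-t}N_t.$$
Thus $\rho$ is a standard exponential variable, its drift is $b$, and the joint density is as stated. By Theorem \ref{negative} and Proposition \ref{equiv}, $\rho$ is not reducible.
\end{proof}

\end{document}
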